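\documentclass[12pt,twoside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\om}{\omega}
\DeclareMathOperator{\dimm}{dim_M}
\DeclareMathOperator{\dimum}{\overline{dim}_M}
\DeclareMathOperator{\dimlm}{\underline{dim}_M}
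\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{Overlapping nonlinear attractors of Kakeya type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the Hausdorff and Minkowski dimensions of the attractor
  are given by the singular value pressure for every member of a
  $C^1$-open class of non-conformal iterated function systems in the
  plane. The pieces may overlap, as long as they cross transversally.
  No projection condition, bunching, or H\"older continuity of the
  derivatives is needed. This answers a question of K\"aenm\"aki and
  Shmerkin on nonlinear perturbations of self-affine sets of Kakeya
  type.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_1,\ldots,f_\kappa$ be contractions taking a closed subset of
the plane into itself. Such a collection is called an \emph{iterated
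function system (IFS)}. Its \emph{attractor} is the only nonempty
compact set satisfying
\[
  E=\bigcup_{i=1}^\kappa f_i(E),
\]
see \cite{Hutchinson}. This article concerns the dimension of $E$ when
three difficulties occur together: the maps are not conformal, they
are not affine, and the pieces $f_i(E)$ overlap.

The expected value of the dimension is $\min\{2,s\}$, where $s$ is the
singularity dimension introduced by Falconer
\cite{Falconer1988,Falconer1994}. K\"aenm\"aki and Shmerkin
\cite[Theorem 3.3]{KS} proved that $s$ is the Minkowski dimension of
every \emph{self-affine set of Kakeya type}. In their class the pieces
may overlap, but the linear parts map a cone to disjoint subcones, and
certain projections of $E$ are assumed to have positive length. They
left open whether the result survives nonlinear perturbations
\cite[Remark 6.6(2)]{KS}. As they observed, the bunching condition
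which controls the shape of cylinders in \cite{Falconer1994} fails in
this class.

The affine theory has since advanced a great deal. B\'ar\'any, Hochman
and Rapaport \cite{BHR} found the Hausdorff dimension of strongly
irreducible planar self-affine sets under the strong open set
condition, and Li, Pan and Zhang \cite{LPZ} did so for Zariski dense
systems in all dimensions. Hochman and Rapaport \cite{HR} need only
exponential separation in the plane, so their theorem covers those
sets of \cite{KS} whose linear parts are strongly irreducible.

Less is known for nonlinear maps. Feng and Simon \cite{FS1} showed
that $s$ is an upper bound for every $C^1$ system. Equality for almost
every parameter is known in some families with triangular derivatives
\cite{FS2,BK}. Recently Li, Pan, Tong and Xu \cite{LPTX} proved
equality for planar $C^{1+\alpha}$ systems which are dominated and
irreducible, provided that the pieces $f_i(E)$ are disjoint.

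We define systems of Kakeya type in the $C^1$ category by requiring an
invariant cone, and requiring that different pieces point in different
directions wherever they meet. Our main result (Theorem
\ref{thm:main}) is that
\begin{equation} \label{eq:formula}
  \dimh(E)=\dimm(E)=\min\{2,s\}
\end{equation}
for every irreducible system of this type. The class is $C^1$-open,
and irreducibility is an open and dense condition in it. In comparison
with \cite{KS}, the maps are nonlinear, the projection condition is
gone, and the Hausdorff dimension is found. In comparison with the
result of \cite{LPTX} just quoted, the pieces may overlap and the maps
need only be $C^1$. We know of no earlier proof of \eqref{eq:formula}
for a $C^1$-open set of overlapping systems with $s<2$.

Two further results concern the hypotheses. Without irreducibility the
formula for the Hausdorff dimension is false, even in the class of
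\cite{KS}. The formula for the Minkowski dimension nevertheless holds
on a $C^1$-neighborhood of that class under a weak projection
condition (Theorem \ref{thm:minkowski}); this contains the theorem of
\cite{KS}. If no condition at all is placed on the overlaps, then
\eqref{eq:formula} still holds for a generic system with an invariant
cone (Theorem \ref{thm:generic}).

The proof draws on several earlier ideas. We split the dimension of a
measure along and across the strong stable leaves, following
Ledrappier and Young \cite{LY} and Feng and Hu \cite{FengHu}; for
general $C^{1+\alpha}$ systems see \cite{BRH2026}. The overlaps are
handled by a version of C\'ordoba's argument \cite{Cordoba}, which
also underlies \cite{KS}. We then show that positive dimension along
the leaves forces full dimension across them. This principle, and the
comparison of two nearby projections, are used in \cite{Wu,LPTX,LPZ}
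together with an entropy increase theorem of Wu. Here we use the
Lebesgue density theorem instead, in the spirit of the drift arguments
of \cite{BQ,BRH2017}, and so we can do without bounded distortion.

In \S\ref{sec:dominated} we fix the notation and describe the
cylinders of a dominated system. Systems of Kakeya type and the main
result are presented in \S\ref{sec:kakeya}, and the proof occupies
\S\ref{sec:proof}. The two further results are proved in
\S\ref{sec:conditions}. Examples and remaining problems are collected
in \S\ref{sec:examples}.

\section{Dominated systems} \label{sec:dominated}

Let $I=\{1,\ldots,\kappa\}$ with $\kappa\ge2$, and let $I^*$ and
$I^\infty$ be the sets of finite and infinite words. We write $|\iii|$
for the length of a word, $\iii|_n$ for its first $n$ letters,
$[\iii]$ for the corresponding cylinder, $\iii\land\jjj$ for the
common beginning of two words, and $\sigma$ for the left shift. The
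implicit constants in $\lesssim$ and $\asymp$ depend only on the IFS.
The angle between two vectors means the angle between the lines they
span.

Fix a compact convex set $K\subset\R^2$ with nonempty interior. A
\emph{$C^1$ IFS} is a collection $\Phi=\{f_i\}_{i\in I}$ of injective
$C^1$ maps $f_i\colon K\to\inter K$ whose derivatives are everywhere
invertible and of norm less than $1$. Such maps are bi-Lipschitz
contractions. For $\iii\in I^n$ put
$f_\iii=f_{i_1}\circ\cdots\circ f_{i_n}$, $K_\iii=f_\iii(K)$ and
$E_\iii=f_\iii(E)$. For $\iii\in I^\infty$ let $\pi(\iii)$ be the only
point of $\bigcap_nK_{\iii|_n}$, so that $E=\pi(I^\infty)$. The
\emph{iterates} $\Phi^q=\{f_\iii\}_{\iii\in I^q}$ have the same
attractor.

Let $\alpha_1(A)\ge\alpha_2(A)$ be the singular values of a matrix
$A$. Let $\fii^t(A)$ be $\alpha_1(A)^t$ for $0\le t\le1$,
$\alpha_1(A)\alpha_2(A)^{t-1}$ for $1\le t\le2$, and $|\det A|^{t/2}$
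for $t\ge2$. The \emph{singularity dimension} $s$ is the zero of the
strictly decreasing function
\[
  P(t)=\lim_{n\to\infty}\tfrac1n\log\sum_{\iii\in I^n}
  \max_{x\in K}\fii^t\bigl(Df_\iii(x)\bigr).
\]
By \cite{FS1}, every $C^1$ IFS satisfies
\begin{equation} \label{eq:upper}
  \dimum(E)\le\min\{2,s\}.
\end{equation}

We call $\Phi$ \emph{dominated} if, after a rotation of the
coordinates, there is a cone $\CC=\{v:|v_2|\le\beta|v_1|\}$, with
$\beta>0$, such that
\[
  Df_i(x)\bigl(\CC\setminus\{0\}\bigr)\subset\inter\CC
  \qquad\text{for all }i\in I\text{ and }x\in K.
\]
Since $K$ is connected, each $Df_i$ either preserves the two halves of
$\CC$ everywhere or exchanges them everywhere. Fix $x_0\in K$ and
write $\alpha_k(\iii)=\alpha_k(Df_\iii(x_0))$. The next lemma says
that $K_\iii$ is a possibly curved tube of length $\alpha_1(\iii)$ and
width $\alpha_2(\iii)$, up to subexponential errors.

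\begin{lemma} \label{lem:geometry}
  Suppose $\Phi$ is dominated. There are a narrower cone
  $\CC_0=\{|v_2|\le\beta_0|v_1|\}$, a number $0<\theta<1$, a
  nondecreasing sequence $D_n\ge1$ with $\log D_n=o(n)$, and a
  continuous map $e\colon I^\infty\to\CC_0\cap\{v_1=1\}$ with
  $Df_i(\pi(\jjj))e(\jjj)$ parallel to $e(i\jjj)$, such that the
  following hold for $\iii\in I^n$, distinct $x,y\in K$, and
  $v=f_\iii(y)-f_\iii(x)$.
  \begin{enumerate}
  \item[(i)] The ratios $\alpha_k(Df_\iii(x))/\alpha_k(\iii)$ and
    $\alpha_k(\iii\jjj)/(\alpha_k(\iii)\alpha_k(\jjj))$, for
    $\jjj\in I^*$, lie in $[D_n^{-1},D_n]$. Also
    $\alpha_2(\iii)\lesssim\theta^n\alpha_1(\iii)$.
  \item[(ii)] $D_n^{-1}\alpha_2(\iii)|x-y|\le|v|\le
    D_n\alpha_1(\iii)|x-y|$.
  \item[(iii)] If $y-x\in\CC$, then $v\in\CC_0$ and
    $|v|\ge D_n^{-1}\alpha_1(\iii)|x-y|$. Moreover, the angle between
    $v$ and $e(\jjj)$, for $\jjj\in[\iii]$, tends to zero uniformly as
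    $n\to\infty$.
  \item[(iv)] If the angle between $v$ and $e(\jjj)$ is at least
    $\eps$ for some $\jjj\in[\iii]$, then
    $|v|\le C_\eps D_n\alpha_2(\iii)|x-y|$. In particular,
    $|v|\lesssim D_n\alpha_2(\iii)|x-y|$ if $v\notin\CC_0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\mathcal M$ be the union of the convex hulls of the sets
  $Df_i(K)$. It is compact, and we choose $\CC_0$ so that every member
  of $\mathcal M$ maps $\CC\setminus\{0\}$ into $\inter\CC_0$. In a
  basis formed by the edges of a half of $\CC$, each of these matrices
  has entries of one sign, bounded away from zero. We use the
  following standard facts on such matrices; compare
  \cite[\S3--4]{KS}. Let $B$ be a product of $n$ of them. All entries
  of $B$ are comparable, so $|Bw|\asymp\|B\||w|$ for $w\in\CC$. The
  cone $B(\CC)$ has angular width $\lesssim\theta^n$, and
  $\alpha_2(B)\lesssim\theta^n\alpha_1(B)$. Finally, changing the
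  $k$th factor by $\eps_k$ within $\mathcal M$, for each $k$,
  multiplies each entry of $B$ by $\exp(O(\sum_k\eps_k))$.

  Let $e(\jjj)$ span the intersection of the nested cones
  $Df_{\jjj|_n}(\pi(\sigma^n\jjj))\CC$. It is continuous and has the
  stated invariance.

  By convexity $v=A_1\cdots A_n(y-x)$, where $A_k\in\mathcal M$ is the
  average of $Df_{i_k}$ over a segment with endpoints in
  $K_{i_{k+1}\cdots i_n}$. By uniform continuity there is a sequence
  $\eps_m\to0$ such that $A_k$ is within $\eps_{n-k}$ of the $k$th
  factor of $Df_\iii(z)$, for every $z\in K$. Put
  $\log D_n=C(1+\eps_0+\cdots+\eps_n)$ with $C$ large. The facts above
  and the multiplicativity of the determinant give (i), the upper
  bound in (ii), and the first claim of (iii). For the second claim,
  note that $v\in A_1\cdots A_m\CC$, and that for fixed $m$ the matrix
  $A_1\cdots A_m$ is uniformly close to
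  $Df_{\jjj|_m}(\pi(\sigma^m\jjj))$ when $n$ is large.

  The remaining claims are trivial for bounded $n$. Fix $m$ so large
  that $\det A_k$ is bounded away from zero for $k\le n-m$, and let
  $B=A_1\cdots A_{n-m}$. Then $v=Bw$ with $|w|\asymp|x-y|$, and
  $|\log(\alpha_2(B)/\alpha_2(\iii))|\lesssim1+\eps_0+\cdots+\eps_n$.
  This gives the lower bound in (ii). Comparing areas, we also have
  \begin{equation} \label{eq:area}
    |Bw|\sin\angle\bigl(Bw,B(1,0)\bigr)\lesssim\alpha_2(B)|w|.
  \end{equation}
  For large $n$ the vector $B(1,0)$ is within angle $\eps/2$ of
  $e(\jjj)$, and (iv) follows.
\end{proof}

We record two consequences. Cutting $K_\iii$ by vertical lines at
distance $r$ from each other and using (iv), we see that
\begin{equation} \label{eq:cover}
  \parbox{0.82\textwidth}{if $r\ge D_{|\iii|}\alpha_2(\iii)$, then a
  subset of $K_\iii$ of diameter $d$ can be covered by
  $\lesssim1+d/r$ sets of diameter at most $r$.}
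\end{equation}
Applying \eqref{eq:area} to $B=Df_\iii(x)$, we see that
\begin{equation} \label{eq:strong}
  \{w:Df_\iii(x)w\notin\inter\CC\}\text{ is a cone of angular width }
  \lesssim\theta^{|\iii|}.
\end{equation}

Let $p=(p_i)_{i\in I}$ be a positive probability vector, and put
$p_\iii=p_{i_1}\cdots p_{i_n}$ and $h=-\sum_ip_i\log p_i$. Let
$\PP=p^\Z$ be the product measure on two-sided sequences
$\om\in I^\Z$. The symbols $\om|_n$, $\pi(\om)$ and $e(\om)$ refer to
$(\om_1,\om_2,\ldots)$, and $(\om_n)_{n\le0}$ is the \emph{past} of
$\om$. We call the distribution $\mu=\sum_ip_if_i\mu$ of $\pi(\om)$ a
\emph{Bernoulli measure} of $\Phi$.

By Lemma \ref{lem:geometry}, the logarithms of $\alpha_1(\om|_n)$ and
$\alpha_1(\om|_n)\alpha_2(\om|_n)$ are uniformly within $o(n)$ of
Birkhoff sums of continuous functions, namely the logarithms of the
contraction along $e$ and of the Jacobian. Hence there are
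$0<\chi_1<\chi_2$ such that, almost surely,
\begin{equation} \label{eq:lyapunov}
  \alpha_k(\om_{m+1}\cdots\om_n)
  =\exp\bigl(-(n-m)\chi_k+o(|m|+|n|)\bigr),\qquad m<n.
\end{equation}
The \emph{Lyapunov dimension} of $\mu$ is $L(h)$, where
\[
  L(x)=\min\{2,\;x/\chi_1,\;1+(x-\chi_1)/\chi_2\}.
\]

\begin{lemma} \label{lem:approx}
  Suppose $\Phi$ is dominated and $0<t<\min\{2,s\}$. Then some iterate
  of $\Phi$ has a Bernoulli measure of Lyapunov dimension at least
  $t$.
\end{lemma}

\begin{proof}
  Give $\iii\in I^q$ the weight $p_\iii=\fii^t(Df_\iii(x_0))/Z_q$,
  where $Z_q$ normalizes. By Lemma \ref{lem:geometry}(i),
  $\log Z_q=qP(t)+o(q)$, and the exponent $\chi_k$ of this measure is
  within $\log D_q$ of $-\sum_\iii p_\iii\log\alpha_k(\iii)$. Thus
  \[
    h=\min\{t,1\}\chi_1+\max\{t-1,0\}\chi_2+qP(t)+o(q).
  \]
  Since $P(t)>0$, we get $L(h)\ge t$ for large $q$.
\end{proof}

\section{Nonlinear systems of Kakeya type} \label{sec:kakeya}

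The vector $e(\iii)$ is the direction in which the tubes $K_{\iii|_n}$
pass through the point $\pi(\iii)$. We ask that no point be crossed
twice in the same direction.

\begin{definition} \label{def:kakeya}
  A $C^1$ IFS $\Phi$ is of \emph{Kakeya type} if the following hold.
  \begin{enumerate}
  \item[(N1)] $\Phi$ is dominated.
  \item[(N2)] If $\iii,\jjj\in I^\infty$, $i_1\ne j_1$ and
    $\pi(\iii)=\pi(\jjj)$, then $e(\iii)\ne e(\jjj)$.
  \item[(N3)] $E$ is not a single point.
  \end{enumerate}
  A dominated IFS is \emph{irreducible} if for all $x\in E$ and
  $v\in\R^2$ there is $\iii\in I^*$ with $Df_\iii(x)v\in\CC$.
\end{definition}

Some comments are in order. The transversality condition (N2) holds if
\[
  Df_i(x)\CC\cap Df_j(y)\CC=\{0\}
  \quad\text{whenever }i\ne j,\ x,y\in E\text{ and }f_i(x)=f_j(y).
\]
In \cite{KS} the cones are required to be disjoint whether or not the
pieces meet, so the affine systems considered there satisfy
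(N1)--(N3). So does every dominated system with disjoint pieces. A
similar condition appears in the work of Tsujii \cite{Tsujii} on
solenoidal attractors. By cancelling a common beginning, we see that
(N2) is equivalent to the injectivity of
$\iii\mapsto(\pi(\iii),e(\iii))$. Hence (N1)--(N3) pass to iterates,
and so does irreducibility.

For affine maps, irreducibility only excludes a common eigenvector
outside $\CC$. In general, the set of $x\in E$ at which some vector
never enters $\CC$ is closed and is mapped into itself by each $f_i$.
It is therefore empty or all of $E$, and irreducibility can be checked
at a single point.

The geometric input from the Kakeya problem is that transversal tubes
have a small intersection. This does not require the tubes to be
straight.

\begin{proposition} \label{prop:crossing}
  Suppose $\Phi$ is dominated and $\eps>0$. There is $C\ge1$ with the
  following property. If $\iii,\jjj\in I^\infty$, the angle between
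  $e(\iii)$ and $e(\jjj)$ is at least $\eps$, and
  $r\ge D_n\max\{\alpha_2(\iii|_n),\alpha_2(\jjj|_n)\}$, then
  \[
    \diam\{x\in K_{\iii|_n}:\dist(x,K_{\jjj|_n})\le r\}\le Cr.
  \]
\end{proposition}

\begin{proof}
  Let $x,x'$ be in this set, and let $y,y'\in K_{\jjj|_n}$ be within
  distance $r$ of them. Suppose $|x-x'|>Cr$ with $C$ large. Then the
  angle between $x-x'$ and $y-y'$ is less than $\eps/3$. By Lemma
  \ref{lem:geometry}(iv), these vectors are within angle $\eps/3$ of
  $e(\iii)$ and $e(\jjj)$, respectively. This is a contradiction.
\end{proof}

Here is our main result. Recall that $\mu$ is \emph{exact dimensional}
if $\log\mu(B(x,r))/\log r$ tends to a constant $\dim\mu$ as
$r\downarrow0$, for $\mu$-almost every $x$.

\begin{theorem} \label{thm:main}
  Suppose $E\subset\R^2$ is the attractor of an irreducible $C^1$ IFS
  of Kakeya type and $P(s)=0$. Then
  \[
    \dimh(E)=\dimm(E)=\min\{2,s\},
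  \]
  and every Bernoulli measure is exact dimensional, of dimension equal
  to its Lyapunov dimension. These systems form a $C^1$-open set, on
  which $\dimh(E)$ is continuous.
\end{theorem}

We outline the proof, which is given in \S\ref{sec:proof}. The past of
a sequence divides $K$ into strong stable leaves, which run across the
tubes. A Bernoulli measure has a dimension $\gamma_1$ across the
leaves and a dimension $\gamma_2$ along them, and
\[
  \dim\mu=\gamma_1+\gamma_2,\qquad
  h=\gamma_1\chi_1+\gamma_2\chi_2+H_2,
\]
where $H_2\ge0$ is the entropy lost in the overlaps. If $H_2>0$, then
typical points lie on two transversal tubes, each carrying dimension
$\gamma_1$. A count of crossings then gives $\gamma_2\ge\gamma_1$. If
$\gamma_2>0$, then a typical leaf meets two disjoint cylinders. Their
projections along the leaves are nearly proportional at small scales.
They remain so when the leaves are tilted by changing the distant
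past, although the tilt slides one projection relative to the other.
This forces $\gamma_1=1$. Together, the two statements show that no
entropy is lost unless $\dim\mu=2$.

The last sentence of the theorem is a consequence of the following
lemma.

\begin{lemma} \label{lem:stability}
  The dominated systems, the irreducible ones, and those of Kakeya
  type form $C^1$-open sets. On the first of these sets, $s$ and the
  exponents $\chi_k$ (for fixed $p$) are continuous. For each
  $r\ge1$, the irreducible systems are $C^r$-dense among the dominated
  $C^r$ systems.
\end{lemma}

\begin{proof}
  Domination and (N3) are clearly open. If $\{g_i\}$ is $C^1$-close to
  $\{f_i\}$, then $g_\iii(x)$ is close to $f_\iii(x)$ uniformly in
  $\iii$ and $x$. So the corresponding factors of $Dg_\iii(x)$ and
  $Df_\iii(x)$ are uniformly close. By the facts used in Lemma
  \ref{lem:geometry}, $\pi$ and $e$ are jointly continuous in the
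  system and the word. Moreover, given $\eps>0$, a small enough
  perturbation changes each $\log\alpha_k(\iii)$ by at most
  $\eps|\iii|+O(1)$. This proves the continuity claims. The openness
  of (N2) and of irreducibility follows by compactness, since one more
  letter takes a nonzero vector of $\CC$ into $\inter\CC$.

  Suppose $\Phi$ is not irreducible. By \eqref{eq:strong}, at each
  $y\in K$ there is exactly one line $\ell(y)$ which the derivatives
  of the iterates of $f_1$ never bring into $\CC$. At the fixed point
  $x$ of $f_1$ some vector never enters $\CC$ under any word, so
  $Df_2(x)\ell(x)=\ell(f_2(x))$. Composing $f_2$ with a small rotation
  about $f_2(x)$ destroys this equality and does not change $x$ or
  $\ell$. The new system is therefore irreducible.
\end{proof}

\section{Proof of the main result} \label{sec:proof}

Throughout this section, $\Phi$ is dominated and $\mu$ is a Bernoulli
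measure. Other hypotheses are stated when they are needed. The
\emph{height} of a point is its second coordinate.

We begin by constructing the leaves. For $\om\in I^\Z$ and $n\ge0$ let
\[
  F_n=f_{\om_{-n+1}}\circ\cdots\circ f_{\om_0},
\]
so that $F_n(\pi(\om))=\pi(\sigma^{-n}\om)$. For distinct $x,y\in K$
write $x\prec y$ if, for some $n$, the vector $F_n(y)-F_n(x)$ lies in
the half of $\CC$ to which $DF_n$ maps the right half. The same is
then true for all larger $n$. Write $x\sim y$ if neither $x\prec y$
nor $y\prec x$.

By Lemma \ref{lem:geometry}, if $x\prec y$ then $F_n(y)-F_n(x)$
eventually lies in $\CC_0$ and has length at least
$e^{-o(n)}\alpha_1(\om_{-n+1}\cdots\om_0)$. If $x\sim y$, the length
is exponentially smaller than this. Hence each of $x\prec y\prec z$,
$x\prec y\sim z$ and $x\sim y\prec z$ implies $x\prec z$. It follows
that $\sim$ is an equivalence relation, whose classes are linearly
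ordered by $\prec$. We call them the \emph{leaves} of $\om$; they
depend only on the past. Two points are on the same leaf of
$\sigma\om$ if and only if their images under $f_{\om_1}$ are on the
same leaf of $\om$.

Distinct points of a leaf differ by a vector outside $\CC$. So leaves
have zero area, and on a leaf the distance is comparable to the
difference of heights. The relation $\prec$ is open in $(\om,x,y)$,
and $K$ is connected. Therefore the Borel function
\[
  \xi_\om(x)=\LL^2(\{y\in K:y\prec x\})
\]
is continuous in $x$, and $\xi_\om(x)<\xi_\om(y)$ if and only if
$x\prec y$. A \emph{strip} of $\om$ is the preimage of an interval
$J\subset\xi_\om(K)$. Its area is the length of $J$. Since $\CC_0$ is
narrower than $\CC$, there is $c>0$ such that
\begin{equation} \label{eq:between}
  \parbox{0.82\textwidth}{if $y-x$ and $y'-x$ lie in opposite halves
  of $\CC_0$ and have length at least $r$, then each point of
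  $K\cap B(x,cr)$ is between $y$ and $y'$ in the order $\prec$.}
\end{equation}

By \eqref{eq:strong}, there is a unique vector $(\vartheta(\om),1)$
which no $DF_n(\pi(\om))$ maps into $\CC$. Applying \eqref{eq:strong}
for a fixed large $n$ and linearizing $F_n$ at $\pi(\om)$, we get,
uniformly in $\om$,
\begin{equation} \label{eq:tangent}
  \angle\bigl(y-x,(\vartheta(\om),1)\bigr)\to0
  \quad\text{as }x,y\to\pi(\om),\ x\sim y,\ x\ne y.
\end{equation}

Fix $r_1>0$ small compared with $\dist(E,\partial K)$. A horizontal
line within distance $r_1$ of $\pi(\om)$ contains points of $K$ on
both sides of $\pi(\om)$ in the order. It thus meets the leaf of
$\pi(\om)$, in exactly one point. These points form an arc
$\Gamma_0(\om)$. Define
\[
  \Gamma_n(\om)=f_{\om|_n}\bigl(\Gamma_0(\sigma^n\om)\bigr),\qquad
  S_n(\om)=\xi_\om^{-1}\bigl(\xi_\om(K_{\om|_n})\bigr).
\]
Thus $\Gamma_n(\om)$ is an arc in the leaf of $\pi(\om)$, and
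$S_n(\om)$ is the strip formed by the leaves meeting $K_{\om|_n}$,
with $S_0=K$. Their preimages under $f_{\om_1}$ are
$\Gamma_{n-1}(\sigma\om)$ and $S_{n-1}(\sigma\om)$.

\begin{lemma} \label{lem:sizes}
  There is $c>0$ such that for all $\om$ and $m\ge n\ge1$,
  \begin{enumerate}
  \item[(i)] $S_n(\om)\supset
    B\bigl(\pi(\om),cD_n^{-1}\alpha_1(\om|_n)\bigr)$,
  \item[(ii)] $\Gamma_n(\om)$ contains all points of its leaf in
    $B\bigl(\pi(\om),cD_n^{-1}\alpha_2(\om|_n)\bigr)$,
  \item[(iii)] $\diam(S_m(\om)\cap K_{\om|_n})\lesssim
    D_m\alpha_1(\om|_m)+D_n\alpha_2(\om|_n)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (i), apply Lemma \ref{lem:geometry}(iii) and \eqref{eq:between}
  to the images of $\pi(\sigma^n\om)\pm(r_1,0)$ under $f_{\om|_n}$.
  For (ii), apply Lemma \ref{lem:geometry}(ii) to the endpoints of
  $\Gamma_0(\sigma^n\om)$, and note that the height is monotone along
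  an arc in a leaf. Finally, a point of $S_m(\om)\cap K_{\om|_n}$ is
  on the same leaf as a point of $K_{\om|_m}\subset K_{\om|_n}$. So
  (iii) follows from Lemma \ref{lem:geometry}(ii) and (iv).
\end{proof}

Let $\FF_0\subset\FF_1\subset\FF_2$ be the $\sigma$-algebras generated
by the past, by the past and $\xi_\om(\pi(\om))$, and by the past and
$\pi(\om)$. The maps are injective and respect the leaves, so
\begin{equation} \label{eq:algebras}
  \FF_k\text{ and }\om_1\text{ together generate }\sigma^{-1}\FF_k.
\end{equation}
Put $J_k(\om)=-\log\PP([\om_1]\mid\FF_k)(\om)$ and
$H_k=\int J_k\,d\PP$. Then $h=H_0\ge H_1\ge H_2$, and $H_2$ is the
conditional entropy of $\om_1$ given $\pi(\om)$. Define
\[
  \gamma_1=(H_0-H_1)/\chi_1,\qquad\gamma_2=(H_1-H_2)/\chi_2.
\]
Let $\mu^\om$ be the conditional distribution of $\pi$ given $\FF_1$.
For a fixed past, these measures form the disintegration of $\mu$
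along the leaves.

We use two classical facts. The first is the density theorem on the
line. If $\nu$ is a probability measure on $\R$ and $0\le\rho\le1$ is
a Borel function, then for $\nu$-almost every $t$,
\begin{equation} \label{eq:density}
  \frac1{\nu(J)}\int_J|\rho-\rho(t)|\,d\nu\to0
\end{equation}
as the length of the interval $J\ni t$ tends to zero. Moreover, the
points which lie in an interval $J$ with
$\int_J\rho\,d\nu<\lambda\nu(J)$ form a set of $\rho\nu$-measure at
most $2\lambda$. The intervals need not be centered, since a finite
family of intervals has a subfamily with the same union covering no
point more than twice. The second fact is Maker's theorem
\cite{Maker}: if $g_m\to0$ almost surely and $\sup_m|g_m|$ is
integrable, then $\sum_{j=0}^{m-1}g_{m-j}(\sigma^j\om)=o(m)$ almost
surely.

The next two lemmas adapt the method of \cite{LY,FengHu}.

\begin{lemma} \label{lem:fenghu}
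  Almost surely, as $m\to\infty$ and uniformly in $0\le n\le m$,
  \begin{align*}
    \mu\bigl(S_{m-n}(\sigma^n\om)\bigr)
      &=\exp\bigl(-(m-n)\gamma_1\chi_1+o(m)\bigr),\\
    \mu^\om\bigl(\Gamma_m(\om)\bigr)
      &\le\exp\bigl(-m\gamma_2\chi_2+o(m)\bigr).
  \end{align*}
\end{lemma}

\begin{proof}
  Let $(k,B_m,\nu^\om)$ be either $(1,S_m,\mu)$ or
  $(2,\Gamma_m,\mu^\om)$. Let $\PP_\om$ be the conditional measure of
  $\PP$ given $\FF_{k-1}$, so that $\pi$ has distribution $\nu^\om$
  under $\PP_\om$. Put
  \[
    g_m(\om)=-\log\PP_\om\bigl([\om_1]\mid\pi^{-1}B_m(\om)\bigr).
  \]
  By \eqref{eq:algebras}, the shift takes
  $\PP_\om(\,\cdot\mid[\om_1])$ to $\PP_{\sigma\om}$. Computing
  $\PP_\om([\om_1]\cap\pi^{-1}B_m(\om))$ in two ways gives
  \begin{equation} \label{eq:step}
    \log\nu^{\sigma\om}\bigl(B_{m-1}(\sigma\om)\bigr)
    -\log\nu^\om\bigl(B_m(\om)\bigr)=J_{k-1}(\om)-g_m(\om).
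  \end{equation}

  On an atom of $\FF_{k-1}$, the $\sigma$-algebra $\FF_k$ is generated
  by one real variable: $\xi_\om\circ\pi$ if $k=1$, and the height of
  $\pi$ if $k=2$. The sets $\pi^{-1}B_m(\om)$ correspond to intervals
  shrinking to the value of this variable at $\om$. By the density
  theorem, $g_m\to J_k$ almost surely and
  $\PP(\sup_mg_m>t)\le2\kappa e^{-t}$. Maker's theorem for
  $|g_m-J_k|$ and Birkhoff's theorem now give
  \[
    \sum_{j=n}^{m-1}(J_{k-1}-g_{m-j})(\sigma^j\om)
    =(m-n)\gamma_k\chi_k+o(m).
  \]
  It remains to sum \eqref{eq:step} along the orbit, using
  $\mu(S_0)=1$ and $\mu^\om(\Gamma_0)\le1$.
\end{proof}

\begin{lemma} \label{lem:exact}
  For each $\chi_1<t<\chi_2$, almost surely
  \begin{equation} \label{eq:tube}
    f_{\om|_n}\mu\bigl(B(\pi(\om),e^{-tn})\bigr)
    =\exp\bigl(-n\gamma_1(t-\chi_1)+o(n)\bigr).
  \end{equation}
  Furthermore, $\gamma_1\le1$, and $\mu$ is exact dimensional with
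  $\dim\mu=\gamma_1+\gamma_2$. If $E$ is not a single point, then
  $\dim\mu>0$.
\end{lemma}

\begin{proof}
  Write $B=B(\pi(\om),e^{-tn})$, and let $\eps>0$ be small. By Lemma
  \ref{lem:sizes} and \eqref{eq:lyapunov}, for large $n$ we have
  $B\subset S_m(\om)$ if $m=\lfloor n(t-\eps)/\chi_1\rfloor$, and
  $S_m(\om)\cap K_{\om|_n}\subset B$ if
  $m=\lceil n(t+\eps)/\chi_1\rceil$. Since
  $f_{\om|_n}\mu(S_m(\om))=\mu(S_{m-n}(\sigma^n\om))$, Lemma
  \ref{lem:fenghu} gives \eqref{eq:tube}.

  By \eqref{eq:cover}, with probability tending to one $K_{\om|_n}$ is
  covered by $e^{n(t-\chi_1+\eps)}$ sets of diameter at most
  $e^{-tn}$. Given $\om|_n$, the point $\pi(\om)$ has distribution
  $f_{\om|_n}\mu$. Hence $f_{\om|_n}\mu(B)\ge e^{-n(t-\chi_1+2\eps)}$
  with probability tending to one, and so $\gamma_1\le1$.

  For each $x\in E$, the numbers
  \[
    q_n(\iii,x)=\frac{p_\iii f_\iii\mu(B(x,e^{-tn}))}{\mu(B(x,e^{-tn}))},
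    \qquad\iii\in I^n,
  \]
  add up to $1$. Thus $q_n(\om|_n,\pi(\om))/\PP([\om|_n]\mid\FF_2)(\om)$
  has expectation at most $1$, and by the Borel--Cantelli lemma it is
  eventually at most $n^2$. By \eqref{eq:algebras} and Birkhoff's
  theorem, the denominator is $e^{-nH_2+o(n)}$. Using \eqref{eq:tube},
  we get
  \[
    -\log\mu(B)\le n\bigl(h-H_2+\gamma_1(t-\chi_1)\bigr)+o(n)
    =n(\gamma_1t+\gamma_2\chi_2)+o(n).
  \]
  Letting $t\uparrow\chi_2$ shows that the upper local dimension is
  almost everywhere at most $\gamma_1+\gamma_2$.

  For the lower bound, fix a typical past. Let $G$ be the set of $x$
  such that, for all $r\le2r_0$, the smallest strip containing
  $B(x,r)$ has measure at most $r^{\gamma_1-\eps}$, and the
  conditional measure on the leaf of $x$ gives $B(x,r)$ mass at most
  $r^{\gamma_2-\eps}$. By Lemmas \ref{lem:sizes} and \ref{lem:fenghu},
  $\mu(G)\to1$ as $r_0\downarrow0$. If $x\in G$ and $r\le r_0$, then
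  integration over the leaves gives
  \[
    \mu\bigl(G\cap B(x,r)\bigr)\le r^{\gamma_1-\eps}(2r)^{\gamma_2-\eps}.
  \]
  Since $\mu(G\cap B(x,r))/\mu(B(x,r))\to1$ almost everywhere on $G$
  \cite[Corollary 2.14]{Mattila}, the lower bound follows.

  If $\dim\mu=0$, then $H_2=h$, so $\om_1$ and $\pi(\om)$ are
  independent. This means that $f_i\mu=\mu$ for all $i$, which forces
  $E$ to be a point.
\end{proof}

Suppose that $\nu_1,\nu_2\ll\mu$ are finite measures which are not
mutually singular. On a set of positive $\nu_1$-measure, the ratio
$\nu_2(B(x,r))/\mu(B(x,r))$ has a positive limit. Exact dimensionality
and Egorov's theorem thus give
\begin{equation} \label{eq:pairs}
  (\nu_1\times\nu_2)\bigl(\{(x,y):|x-y|\le r\}\bigr)
  \ge r^{\dim\mu+o(1)}\qquad\text{as }r\downarrow0.
\end{equation}
We can now deal with the overlaps.

\begin{proposition} \label{prop:kakeya}
  If $\Phi$ satisfies {\rm(N2)} and $H_2>0$, then
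  $\gamma_2\ge\gamma_1$.
\end{proposition}

\begin{proof}
  Choose a point according to $\mu$, and then two conditionally
  independent codings of it. Since $H_2>0$, with positive probability
  their first letters differ, and then so do their directions. As $e$
  is continuous, there are words $\kkk_1,\kkk_2$ such that the compact
  sets $e([\kkk_1])$ and $e([\kkk_2])$ are disjoint, and the pair of
  codings lies in $[\kkk_1]\times[\kkk_2]$ with positive probability.
  The latter means that $f_{\kkk_1}\mu$ and $f_{\kkk_2}\mu$ are not
  mutually singular.

  Write $d=\dim\mu$ and fix $\chi_1<t<\chi_2$. By Egorov's theorem
  there is $G\subset I^\infty$ on which \eqref{eq:tube}, the estimate
  \eqref{eq:lyapunov} with $m=0$, and the convergence to the local
  dimension are uniform. Let $\nu_j$ be the image under $\pi$ of the
  restriction of $\PP$ to $G\cap[\kkk_j]$. If $G$ is large enough,
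  then $\nu_1$ and $\nu_2$ are still not mutually singular. Let $n$ be
  large and $r=e^{-tn}/C$, with $C$ from Proposition
  \ref{prop:crossing}.

  We split the left side of \eqref{eq:pairs} according to the first
  $n$ letters $\iii,\jjj$ of the two codings. Suppose that the pair
  $(\iii,\jjj)$ contributes. By Proposition \ref{prop:crossing}, each
  of $x$ and $y$ is confined to a set of diameter at most $e^{-tn}$.
  These sets meet $\pi(G\cap[\iii])$ and $\pi(G\cap[\jjj])$,
  respectively. By \eqref{eq:tube}, the contribution is at most
  \[
    p_\iii p_\jjj\exp\bigl(-2n\gamma_1(t-\chi_1)+o(n)\bigr).
  \]
  For fixed $\iii$, all contributing sets $K_\jjj$ lie in a ball of
  radius $e^{-n\chi_1+o(n)}$ centered in $\pi(G)$. So the sum of their
  weights $p_\jjj$ is at most $e^{-nd\chi_1+o(n)}$. Summing over
  $\iii$ and comparing with \eqref{eq:pairs}, we obtain
  \[
    dt\ge d\chi_1+2\gamma_1(t-\chi_1).
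  \]
  Hence $\gamma_1+\gamma_2=d\ge2\gamma_1$.
\end{proof}

It remains to show that $\gamma_2>0$ implies $\gamma_1=1$. We measure
the width of strips after applying $F_N$, because there the leaves are
almost parallel lines. Put
\[
  y_N=\pi(\sigma^{-N}\om),\qquad e_N=e(\sigma^{-N}\om),\qquad
  \delta_N=\diam F_N\bigl(\Gamma_0(\om)\bigr).
\]
Let $N$ be larger than a suitable constant. By \eqref{eq:between}, for
each $z\in K$ there is a unique number $u_N(z)$ such that $F_N(z)$ and
$y_N+u_N(z)\delta_Ne_N$ are on the same leaf of $\sigma^{-N}\om$, and
\begin{equation} \label{eq:ubound}
  |u_N(z)|\lesssim|F_N(z)-y_N|/\delta_N.
\end{equation}
The function $u_N$ is a strictly monotone function of $\xi_\om$. Hence
preimages of intervals under $u_N$ are strips of $\om$. We write
\[
  W_N(R)=\{z\in K:|u_N(z)|\le R\}.
\]

These strips are thin. Indeed, let $R\ge1$, $z\in W_N(R)$ and
$v=F_N(z)-y_N$. If $v\in\CC_0$, then $|v|\lesssim R\delta_N$. Applying
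Lemma \ref{lem:geometry}(iv) to $\delta_N$, and to $v$ when
$v\notin\CC_0$, we get
$|v|\lesssim RD_N\alpha_2(\om_{-N+1}\cdots\om_0)$ in both cases. Lemma
\ref{lem:geometry}(iii) then bounds the diameter of each horizontal
section of $W_N(R)$, and we conclude that
\begin{equation} \label{eq:thin}
  \LL^2\bigl(W_N(R)\bigr)\lesssim RD_N^2\theta^N.
\end{equation}

\begin{lemma} \label{lem:flat}
  Suppose $\Phi$ is irreducible and $\gamma_2>0$. There is $C\ge1$
  such that for each $\eta>0$ there is $0<\tau<1$ with
  \[
    \liminf_{M\to\infty}\frac1M\sum_{N\le M}
    \PP\Bigl(\mu\bigl(W_N(\tau)\bigr)\le
    \frac CR\,\mu\bigl(W_N(R)\bigr)\Bigr)\ge1-\eta
  \]
  for every $R\ge C$.
\end{lemma}

\begin{proof}
  \emph{Step 1: tilting the leaves.} Let $\tilde\om$ agree with $\om$
  at all indices larger than $-N$. It has the same $F_N$, $y_N$ and
  $e_N$. Write $u=u_N$, and define $\tilde u$ in the same way, with
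  the same $\delta_N$, but using the leaves of $\sigma^{-N}\tilde\om$.
  The bound \eqref{eq:thin} also holds for $\{|\tilde u|\le R\}$. Put
  $\vartheta=\vartheta(\sigma^{-N}\om)$ and
  $\tilde\vartheta=\vartheta(\sigma^{-N}\tilde\om)$.

  Fix $l_0$ such that $\diam K_\iii\le r_1$ for $\iii\in I^{l_0}$. For
  $z\in K_{\om|_{l_0}}$, let $z^*$ be the point of $\Gamma_0(\om)$
  with the same height as $z$, and let $b(z)$ be the height of
  $(F_N(z^*)-y_N)/\delta_N$. Then $|b|\le1$. Since $F_N$ maps the arc
  $\Gamma_0(\om)$ injectively into a leaf, $b(z)$ is a monotone
  function of the height of $z$.

  Apply Lemma \ref{lem:geometry}(iii) to $z$ and $z^*$, and
  \eqref{eq:tangent} to $F_N(z^*)$ and $y_N$. This gives a number
  $a=a(z)$ with
  \[
    (F_N(z)-y_N)/\delta_N=ae_N+b(z)(\vartheta,1)+o(1+|a|),
  \]
  uniformly as $N\to\infty$. By \eqref{eq:tangent} again, $u(z)e_N$
  and $\tilde u(z)e_N$ are, up to an error of the same kind, the
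  projections of this vector to $\R e_N$ along $(\vartheta,1)$ and
  $(\tilde\vartheta,1)$. Therefore
  \begin{equation} \label{eq:shear}
    \tilde u=u+\Delta b+o(1+|u|)\quad\text{on }K_{\om|_{l_0}},
  \end{equation}
  where $\Delta$ does not depend on $z$ and
  $|\Delta|\asymp|\vartheta-\tilde\vartheta|\lesssim1$.

  \emph{Step 2: a random configuration.} Choose $k$ with
  $2/(k+1)<\eta/5$. Let $\om,\om^1,\ldots,\om^k$ have distribution
  $\PP$ and be conditionally independent copies of each other given
  $\sigma^{-l_0}\FF_1$. They share the past and the letters with
  indices $1,\ldots,l_0$, and their images under $\pi$ lie on one
  leaf. Form $\tilde\om,\tilde\om^1,\ldots,\tilde\om^k$ by replacing
  the letters with indices at most $-N$ by one independent sample,
  common to all. Each of these sequences again has distribution $\PP$.

  We consider five events, depending on $l\ge l_0$ and $0<\tau_0<1$.
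  In them, $\om'$ runs through the $2k$ sequences $\om^j$ and
  $\tilde\om^j$, and $\rho(\om')=\PP([\om'|_l]\mid\FF_1)(\om')$.
  \begin{enumerate}
  \item[(A)] One of the sets $K_{\om^j|_l}$ lies entirely above
    $K_{\om|_l}$ in height, and another entirely below it.
  \item[(B)] $|\vartheta-\tilde\vartheta|\ge\tau_0$.
  \item[(C)] $\diam F_N(\Gamma_l(\om))\ge\tau_0\delta_N$.
  \item[(D)] $\rho(\om')\ge\tau_0$ for each $\om'$.
  \item[(E)] For each $\om'$, if $S\subset W$ are strips of $\om'$,
    $\pi(\om')\in W$, and the area of $W$ obeys the bound in
    \eqref{eq:thin}, then
    \[
      \bigl|p_{\om'|_l}f_{\om'|_l}\mu(S)-\rho(\om')\mu(S)\bigr|
      \le\tau_0^2R^{-1}\mu(W).
    \]
  \end{enumerate}
  We claim that $l$ and $\tau_0$ can be chosen, independently of $R$,
  so that each event fails with probability at most $\eta/5$ on
  average over $N\le M$, for large $M$.

  Since $\gamma_2>0$, the measures $\mu^\om$ have no atoms, by Lemma
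  \ref{lem:fenghu}. So the $k+1$ points almost surely have distinct
  heights. By symmetry, $\pi(\om)$ is the highest or the lowest with
  probability $2/(k+1)$. This settles (A) for large $l$, which we now
  fix.

  By irreducibility and compactness, there is $n$ such that every
  vector at every point of $E$ is taken into $\CC$ by some word of
  length $n$. A given vector is therefore almost surely taken into
  $\CC$ by an independent past. Hence $\vartheta\ne\tilde\vartheta$
  almost surely. The distribution of this pair does not depend on $N$,
  which settles (B) for small $\tau_0$.

  For (C), note that $\Gamma_l(\om)\subset\Gamma_0(\om)$ and
  $\diam F_N(\Gamma_l(\om))=\delta_{N+l}(\sigma^l\om)$. Thus the
  functions $\log\delta_N-\log\delta_{N+l}\circ\sigma^l$ are
  nonnegative. Their expectations telescope, and
  $|\log\delta_N|\lesssim N$, so the sum of these expectations over
  $N\le M$ is $\lesssim l(M+l)$. By Markov's inequality, the average
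  probability that (C) fails is $\lesssim l/\log(1/\tau_0)$ for
  $M\ge l$.

  Since $\rho>0$ almost surely, (D) is also settled for small
  $\tau_0$. Finally, for a fixed past, $\PP([\kkk]\mid\FF_1)$ is the
  density of $\xi_\om(p_\kkk f_\kkk\mu)$ with respect to $\xi_\om\mu$.
  So by \eqref{eq:density}, the probability of (E) tends to one as
  $N\to\infty$, for any fixed $\tau_0$ and $R$.

  \emph{Step 3: the estimate.} Suppose that (A)--(E) hold, that $R$
  exceeds a suitable constant, and that $N$ is large in terms of $R$
  and $\tau_0$. Write $W=W_N(R)$. Let $K^1$ and $K^2$ be the two sets
  in (A). The ranges of $b$ on them lie on opposite sides of its range
  on $\Gamma_l(\om)$, which has length $\gtrsim\tau_0$ by (C). By (B),
  the ranges of $\Delta b$ on $K^1$ and $K^2$ are separated by a gap
  of length $\gtrsim\tau_0^2$. Subtract the midpoint of this gap from
  $\tilde u$, and exchange $K^1$ and $K^2$ if necessary. Then
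  \eqref{eq:shear} gives
  \begin{equation} \label{eq:slide}
  \begin{aligned}
    -C_0\le\tilde u-u&\le-2\tau&&\text{on }K^1\cap W,\\
    2\tau\le\tilde u-u&\le C_0&&\text{on }K^2\cap W,
  \end{aligned}
  \end{equation}
  where $\tau=c\tau_0^2$, and $c$ and $C_0$ depend only on the IFS. It
  also shows that the strip $\tilde W=\{|\tilde u|\le R/2\}$ contains
  the points $\pi(\om^j)$, and that
  $\tilde W\cap(K^1\cup K^2)\subset W$.

  Renumber the samples so that $K^j=K_{\om^j|_l}$ for $j=1,2$. Put
  \[
    m_j=p_{\om^j|_l}f_{\om^j|_l}\mu,\qquad
    \nu_j=m_j/\rho(\om^j),\qquad
    c_j=\rho(\tilde\om^j)/\rho(\om^j).
  \]
  By (D) and (E),
  $\tfrac12\tau_0\mu(\tilde W)\le m_1(\tilde W)\le m_1(W)\le\mu(W)$.
  Writing $w=\mu(W)/R$, we deduce from (D) and (E) that
  \begin{equation} \label{eq:proportional}
    |\nu_j(S)-\mu(S)|\le w,\qquad
    |\nu_j(\tilde S)-c_j\mu(\tilde S)|\le2w
  \end{equation}
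  for all strips $S\subset W$ of $\om$ and $\tilde S\subset\tilde W$
  of $\tilde\om$. Consider the function
  \[
    g(t)=\nu_1\bigl(W\cap\{\tilde u\le t\}\bigr)
        -\nu_2\bigl(W\cap\{\tilde u\le t\}\bigr).
  \]
  By \eqref{eq:slide} and the first bound in \eqref{eq:proportional},
  \begin{align*}
    g(0)&\ge\nu_1(W\cap\{u\le2\tau\})-\nu_2(W\cap\{u\le-2\tau\})\\
        &\ge\mu\bigl(W_N(\tau)\bigr)-2w,\\
    g(t)&\le\nu_1(W\cap\{u\le t+C_0\})-\nu_2(W\cap\{u\le t-C_0\})\\
        &\le\mu\bigl(W\cap\{|u-t|\le C_0\}\bigr)+2w.
  \end{align*}
  By the second bound, for $-R/2\le t<t'\le R/2$,
  \[
    \bigl|g(t')-g(t)-(c_1-c_2)\mu(\{t<\tilde u\le t'\})\bigr|\le4w.
  \]
  Hence $g(0)\le g(t)+4w$ for all $t\in[0,R/2]$ if $c_1\ge c_2$, and
  for all $t\in[-R/2,0]$ otherwise. The average of
  $\mu(W\cap\{|u-t|\le C_0\})$ over either interval is at most
  $4C_0w$. Thus $\mu(W_N(\tau))\le(4C_0+8)w$, as required.
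\end{proof}

\begin{proposition} \label{prop:drift}
  If $\Phi$ is irreducible and $\gamma_2>0$, then $\gamma_1=1$.
\end{proposition}

\begin{proof}
  Put $\chi=\chi_2-\chi_1$. Fix a small $\eta>0$, take $\tau$ from
  Lemma \ref{lem:flat}, and let $L_N=-\log\mu(W_N(\tau))$. Almost
  surely $\delta_N\ge e^{-N\chi_2+o(N)}$, while $F_N(K_{\om|_n})$ has
  diameter at most $e^{-(N+n)\chi_1+o(N+n)}$. By \eqref{eq:ubound},
  for each $\eps>0$ we eventually have $S_n(\om)\subset W_N(\tau)$
  with $n=\lceil N(\chi+\eps)/\chi_1\rceil$. So by Lemma
  \ref{lem:fenghu},
  \begin{equation} \label{eq:LN}
    \limsup_{N\to\infty}L_N/N\le\gamma_1\chi\qquad\text{almost surely}.
  \end{equation}

  Let $\kkk=\om_{-N+1}\cdots\om_{-N+m}$, so that
  $F_N=f_\kkk\circ F_{N-m}$. By Lemma \ref{lem:geometry}(iv),
  $\delta_N\lesssim D_m\alpha_2(\kkk)\delta_{N-m}$. Apply Lemma
  \ref{lem:geometry}(iii) and \eqref{eq:between} to the images of
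  $y_{N-m}\pm\tau\delta_{N-m}e_{N-m}$ under $f_\kkk$. We find $c>0$
  such that, for large $N$,
  \[
    W_N(R)\subset W_{N-m}(\tau)\qquad\text{if }
    R\le c\tau D_m^{-2}\alpha_1(\kkk)/\alpha_2(\kkk).
  \]
  If $m$ is large, then this condition always holds for $R=\tau$, and
  it holds with probability at least $1-\eta$ for
  $R=e^{m(\chi-\eta)}$. Consequently $L_N-L_{N-m}\ge0$. By Lemma
  \ref{lem:flat}, we also have $L_N-L_{N-m}\ge m(\chi-\eta)-\log C$
  with probability at least $1-2\eta-o(1)$, on average over $N\le M$.

  By \eqref{eq:LN}, the sum of these differences over $N\le M$ is
  almost surely at most $(m\gamma_1\chi+o(1))M$. Applying Fatou's
  lemma to the proportion of those $N\le M$ for which the last lower
  bound fails, we get
  \[
    (1-2\eta)\bigl(m(\chi-\eta)-\log C\bigr)\le m\gamma_1\chi.
  \]
  Letting $m\to\infty$ and then $\eta\downarrow0$ gives
  $\gamma_1\ge1$. The opposite inequality is in Lemma \ref{lem:exact}.
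\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  We have $h-H_2=\gamma_1\chi_1+\gamma_2\chi_2$. By Lemma
  \ref{lem:exact} and Proposition \ref{prop:drift}, either
  $\gamma_2=0$ and $\gamma_1\le1$, or $\gamma_1=1$. In both cases
  \begin{equation} \label{eq:projentropy}
    \dim\mu=\gamma_1+\gamma_2=L(h-H_2).
  \end{equation}
  So far we have used only domination and irreducibility.

  If $H_2=0$, then $\dim\mu=L(h)$. If $H_2>0$, then Proposition
  \ref{prop:kakeya} and (N3) give $\gamma_2\ge\frac12\dim\mu>0$. Hence
  $\gamma_1=1$ and $\gamma_2\ge1$, so that
  $2=\dim\mu\le L(h)\le2$. This proves the claim on Bernoulli
  measures.

  The same applies to all iterates of $\Phi$. Lemma \ref{lem:approx}
  now yields $\dimh(E)\ge\min\{2,s\}$. The theorem follows from
  \eqref{eq:upper} and Lemma \ref{lem:stability}.
\end{proof}

\section{On the projection and transversality conditions}
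\label{sec:conditions}

The class of \cite{KS} contains systems which are not irreducible. For
these some projection condition is needed, and only the Minkowski
dimension can be expected to equal $s$; see Example \ref{ex:carpet}.
We use the following weak form of the condition.
\begin{enumerate}
\item[(P)] Each $E_\iii$ contains an $\alpha_2(\iii)$-separated set
  with at least $e^{-o(|\iii|)}\alpha_1(\iii)/\alpha_2(\iii)$ points.
\end{enumerate}
The projection condition of \cite{KS} says that a certain orthogonal
projection of $E_\iii$ has Lebesgue measure $\gtrsim\alpha_1(\iii)$,
and this implies (P). By Lemma \ref{lem:geometry}(iii), (P) also holds
if a connected subset of $E$ contains two distinct points differing by
a vector in $\CC$. Put
\[
  Q(\Phi)=\limsup_{n\to\infty}\tfrac1n\log\sum_{\iii\in I^n}
  \alpha_2(\iii)/\alpha_1(\iii).
\]

\begin{theorem} \label{thm:minkowski}
  Suppose $\Phi$ is a $C^1$ IFS of Kakeya type with $Q(\Phi)\le0$,
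  which satisfies {\rm(P)}. Then $\dimm(E)=s$. The hypotheses other
  than {\rm(P)} hold on a $C^1$-neighborhood of every affine IFS of
  Kakeya type in the sense of \cite{KS}.
\end{theorem}

\begin{proof}
  Since $\alpha_1\alpha_2=\alpha_1^2\cdot\alpha_2/\alpha_1$, we have
  $P(2)<0$ and $s<2$. The hypotheses pass to iterates. By
  \eqref{eq:upper} and Lemma \ref{lem:approx}, it is thus enough to
  show that $\dimlm(E)\ge1+(h-\chi_1)/\chi_2$ for every $p$.

  Put $\chi=\chi_2-\chi_1$. By Egorov's theorem there are sets
  $Z_n\subset I^n$ with $e^{nh+o(n)}$ elements such that
  \[
    p_\kkk=e^{-|\kkk|h+o(n)},\qquad
    \alpha_k(\kkk)=e^{-|\kkk|\chi_k+o(n)},
  \]
  uniformly over the subwords $\kkk$ of words in $Z_n$. In particular,
  $Q(\Phi)\le0$ gives $h\le\chi$. Let
  $r=D_n\max_{\iii\in Z_n}\alpha_2(\iii)=e^{-n\chi_2+o(n)}$. By (P),
  for each $\iii\in Z_n$ there is an $r$-separated set
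  $Y_\iii\subset E_\iii$ with $e^{n\chi+o(n)}$ points.

  We claim that if $\iii,\jjj\in Z_n$ and $|\iii\land\jjj|=m$, then at
  most $e^{m\chi+o(n)}$ pairs in $Y_\iii\times Y_\jjj$ are at distance
  at most $r$. This is clear if $m=n$. Otherwise write
  $\iii=\kkk\iii'$ and $\jjj=\kkk\jjj'$, where $\kkk=\iii\land\jjj$.
  Under $f_\kkk^{-1}$, such a pair goes to a pair in
  $K_{\iii'}\times K_{\jjj'}$ at distance at most
  $r'=e^{-(n-m)\chi_2+o(n)}$. We may take
  $r'\ge D_n\max\{\alpha_2(\iii'),\alpha_2(\jjj')\}$.

  By (N2) and compactness, there is $\eps>0$ such that two infinite
  words with different first letters, whose points are within distance
  $\eps$, have directions at angle at least $\eps$. If $r'$,
  $\diam K_{\iii'}$ and $\diam K_{\jjj'}$ are all at most $\eps/3$,
  then Proposition \ref{prop:crossing} confines the first point of the
  pair to a set of diameter $r'e^{o(n)}$. If not, then
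  $r'\ge e^{-o(n)}$ and the same is trivially true. The image of this
  set under $f_\kkk$ has diameter at most $re^{m\chi+o(n)}$. The claim
  now follows from \eqref{eq:cover}, since each point of $Y_\iii$
  belongs to a bounded number of pairs.

  Given $\iii$ and $m$, there are at most $e^{(n-m)h+o(n)}$ choices of
  $\jjj$, because their weights add up to at most $p_{\iii|_m}$.
  Counted with multiplicity, the sets $Y_\iii$ have
  $T=e^{n(h+\chi)+o(n)}$ points in total. Since $h\le\chi$, the number
  of pairs of these points at distance at most $r$ is at most
  $Te^{o(n)}$. By the Cauchy--Schwarz inequality, $E$ meets at least
  $Te^{-o(n)}$ squares in a grid of squares of diameter $r$. Hence
  $\dimlm(E)\ge(h+\chi)/\chi_2$, as required.

  For the last assertion, let $A_i$ be the linear parts of a system
  from \cite{KS}. The closed cones $A_i\CC\subset\CC$ meet only at the
  origin, so there is an open cone $G\subset\CC$ disjoint from all of
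  them. The cones $A_\iii G$, for $\iii\in I^*$, are pairwise disjoint
  and have angular width $\gtrsim\alpha_2(\iii)/\alpha_1(\iii)$. Hence
  the sums defining $Q$ tend to zero. For affine maps they are
  submultiplicative up to a constant, so $Q<0$. By Lemma
  \ref{lem:stability} and its proof, both this inequality and
  (N1)--(N3) persist under small perturbations.
\end{proof}

Transversality cannot simply be omitted from Theorem \ref{thm:main},
since two of the maps might coincide. It can be omitted generically,
because a perturbation moves the overlapping pieces across each other.
The next proof combines the familiar averaging over parameters, as in
\cite{Falconer1988}, with \eqref{eq:pairs}.

\begin{theorem} \label{thm:generic}
  Let $r\in\{1,2,\ldots,\infty\}$. The formula \eqref{eq:formula}
  holds on a residual subset of the space of dominated $C^r$ systems
  of $\kappa$ maps on $K$.
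\end{theorem}

\begin{proof}
  By Lemma \ref{lem:stability}, we may work in the open and dense set
  of irreducible systems satisfying (N3). Let $d(\Phi)$ be the
  supremum of $\dim\mu$ over the Bernoulli measures with rational
  weights of all iterates of $\Phi$. For fixed weights, $H_2$ is the
  infimum of the conditional entropies of $\om_1$ given finite
  partitions of $K$ with $\mu$-null boundaries. It is therefore upper
  semicontinuous in $\Phi$. By \eqref{eq:projentropy}, $d$ is lower
  semicontinuous. Since $d(\Phi)\le\dimh(E)$ and $s$ is continuous, it
  suffices by \eqref{eq:upper} to show that $d(\Phi)=\min\{2,s\}$ on a
  dense set.

  Fix $\Phi$. Choose $\kappa$-tuples $V^1,V^2,\ldots$ of polynomial
  maps whose span is uniformly dense in $C(K,\R^2)^\kappa$. Scale them
  so that $\Phi_t=\Phi+\sum_kt_kV^k$ converges uniformly in $C^r$ for
  $t\in[0,1]^\N$, and stays in a given small neighborhood of $\Phi$.
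  Equip $[0,1]^\N$ with the product Lebesgue measure. For each system
  $\Phi_t$, the partial derivative of $\pi(\iii)$ in $t_k$ is the
  value at $V=V^k$ of
  \[
    T_\iii V=\sum_{n\ge1}Df_{\iii|_{n-1}}\bigl(\pi(\sigma^{n-1}\iii)\bigr)
    V_{i_n}\bigl(\pi(\sigma^n\iii)\bigr),
  \]
  and it is continuous in $(t,\iii)$.

  Suppose that $\iii\ne\jjj$ code the same point, and that this point
  has no eventually periodic coding. Let $m$ be the first index with
  $i_m\ne j_m$. In $T_\iii-T_\jjj$ the terms with $n<m$ cancel. Among
  the others, the pair $(i_m,\pi(\sigma^m\iii))$ occurs only once,
  since otherwise $\pi(\sigma^{m-1}\iii)$ would be fixed by some
  $f_\kkk$. Thus $T_\iii-T_\jjj$ is integration against a finite
  matrix-valued measure on $I\times K$ which has an invertible atom.
  It follows that $(T_\iii-T_\jjj)V^k$ and $(T_\iii-T_\jjj)V^l$ are
  linearly independent for some $k$ and $l$.

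  Fix an iterate and rational weights, and let $\mu_t$ be the
  corresponding Bernoulli measure. The set of $(t,\iii,\jjj)$ for
  which such $k$ and $l$ exist is open. It is a countable union of
  products $U\times[\kkk_1]\times[\kkk_2]$, where $U$ is a box and the
  $\kkk_j$ are words of the iterate, on each of which
  $\pi(\iii)-\pi(\jjj)$ is uniformly bi-Lipschitz in a fixed pair of
  variables $(t_k,t_l)$. For such a product, Fubini's theorem gives
  \[
    \int_U(f_{\kkk_1}\mu_t\times f_{\kkk_2}\mu_t)
    \bigl(\{|x-y|\le\delta\}\bigr)\,dt=O(\delta^2).
  \]
  By Fatou's lemma and \eqref{eq:pairs}, the measures
  $f_{\kkk_1}\mu_t$ and $f_{\kkk_2}\mu_t$ are mutually singular for
  almost every $t\in U$ with $\dim\mu_t<2$.

  By Lemma \ref{lem:exact}, $\mu_t$ has no atoms, so the points with
  an eventually periodic coding form a null set. We conclude that, for
  almost every $t$ with $\dim\mu_t<2$, two conditionally independent
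  codings of a $\mu_t$-typical point coincide. That is, $H_2=0$. By
  \eqref{eq:projentropy}, $\dim\mu_t=L(h)$ for almost every $t$. The
  Lyapunov dimension is continuous in the weights, so Lemma
  \ref{lem:approx} gives $d(\Phi_t)=\min\{2,s\}$ for almost every $t$.
\end{proof}

\section{Examples and remarks} \label{sec:examples}

Our first example is an explicit nonlinear neighborhood of a system
from \cite[Example 6.2]{KS}.

\begin{example}
  Let $f_i(x)=A_ix+g_i(x)$ for $i=1,2$, where
  \[
    A_1=\begin{pmatrix}0.4&0.5\\0.1&0.4\end{pmatrix},\qquad
    A_2=\begin{pmatrix}0.4&0.1\\0.5&0.4\end{pmatrix},
  \]
  and $g_1,g_2\colon\R^2\to\R^2$ are any $C^1$ maps such that all
  entries of $Dg_i$ are at most $0.02$ in absolute value. We claim
  that \eqref{eq:formula} holds unless $f_1$ and $f_2$ have the same
  fixed point.

  Every average of $Df_i$ has positive entries, norm less than $0.81$,
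  and determinant at least $0.38^2-0.52\cdot0.12>0$. So the maps are
  injective and form a dominated IFS on a large disc, with $\CC$ the
  union of the first and third quadrants. The nonzero vectors of
  $Df_1(x)\CC$ have slope less than $1$, and those of $Df_2(y)\CC$
  have slope greater than $1$. This gives (N2). Finally, the vector
  $(1,-q)$ is taken into $\CC$ by $Df_1(x)$ if $q\ge1$, and by
  $Df_2(x)$ if $0<q\le1$. Hence the system is irreducible, and Theorem
  \ref{thm:main} applies.
\end{example}

The second example shows that irreducibility cannot be removed from
Theorem \ref{thm:main}.

\begin{example} \label{ex:carpet}
  Consider the affine maps
  \begin{gather*}
    f_1(x,y)=\Bigl(\frac x2,\frac y{100}+\frac x{10}\Bigr),\qquad
    f_2(x,y)=\Bigl(\frac{x+1}2,\frac y{100}+\frac{1-x}{10}\Bigr),\\
    f_3(x,y)=\Bigl(\frac x2,\frac y{100}+1\Bigr).
  \end{gather*}
  The linear parts map the cone $\{|v_2|\le|v_1|/2\}$ to disjoint
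  subcones of its interior, and their transposes also preserve it
  strictly. Since $f_1(1,0)=f_2(0,0)$, the attractor of $\{f_1,f_2\}$
  is a connected set containing $(0,0)$ and $(1,0)$. Hence all the
  hypotheses of \cite{KS} hold. With $a=\log2/\log100$, we get
  $\dimm(E)=s=1+a\log_2(3/2)$.

  We bound the Hausdorff dimension by McMullen's argument
  \cite{McMullen}. Let $Z=1+2^a$ and $p=(2^{a-1},1,2^{a-1})/Z$. Given
  $\iii\in I^\infty$, let $N_n$ be the number of letters other than
  $2$ in $\iii|_n$, and put $m=\lfloor an\rfloor$. Consider the words
  which begin with $\iii|_m$ and have the letter $2$ in the same
  places as $\iii$ up to the index $n$. They have total measure
  $Z^{-n}2^{aN_n-N_m}$, and they code points within distance
  $\lesssim2^{-n}$ of $\pi(\iii)$. As $N_n/n$ is bounded,
  $\limsup_n(aN_n-N_m)/n\ge0$. So the lower local dimension of $\mu$
  is at most $\log_2Z$ at every point of $E$. By the strict concavity
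  of $x\mapsto x^a$,
  \[
    \dimh(E)\le\log_2(1+2^a)<1+a\log_2(3/2)=s.
  \]

  The subsystem $\{f_1,f_3\}$ satisfies (N1)--(N3) and has $Q<0$ and
  $s=1$. Its attractor is a Cantor set of dimension $a$ on the
  vertical axis. Thus (P) cannot be removed from Theorem
  \ref{thm:minkowski}.
\end{example}

We close by indicating what our methods leave open.

\begin{remark}
  (1) If the pieces are tangent somewhere, then Theorem
  \ref{thm:generic} says nothing about a given system. The proof of
  Proposition \ref{prop:kakeya} shows that, for an irreducible system
  satisfying (N3), a Bernoulli measure can have dimension less than
  $L(h)$ only if $e(\om)$ is almost surely a function of $\pi(\om)$
  while $\om_1$ is not. We do not know how to rule this out under a
  nonlinear form of the hypotheses of \cite{HR}.

  (2) The invariant cone takes the place of H\"older continuity
  throughout the proofs, and we do not treat systems without one.

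  (3) The arguments are planar. They apply the density theorem for
  intervals both on the leaves and on the space of leaves, and in
  higher dimensions these cannot both be one-dimensional.
\end{remark}

\end{document}
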